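\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}

\def\C{\mathbb C} \def\R{\mathbb R} \def\Z{\mathbb Z} \def\D{\mathbb D}
\def\G{\Gamma}
\def\PSU{\operatorname{PSU}(1,1)}
\def\Homeo{\operatorname{Homeo}_{+}(S^1)}
\def\tX{\widetilde X} \def\hX{\widehat X}
\def\p{\partial} \def\bp{\bar\partial}
\def\ori{\operatorname{or}}
\def\red{\mathrm{red}}
\def\sign{\operatorname{sign}}

\numberwithin{equation}{section}

\title{Harmonic measures and a Bogomolov inequality\\ for K\"ahler group actions on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}

\begin{document}

\maketitle

\begin{abstract}
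Let $X$ be a compact K\"ahler manifold, or a smooth quasi-projective variety, of dimension $n\geq 2$. We prove that the Euler class $e$ of every action of $\pi_1(X)$ on the circle by homeomorphisms satisfies the Bogomolov type inequality $e^2\cdot[\kappa]^{n-2}\geq 0$ for every K\"ahler class. For an action without invariant probability measure, equality holds exactly when, up to semiconjugacy and a finite covering of the circle, the action factors through a holomorphic map to a hyperbolic orbifold curve or is a projective action with an equivariant holomorphic map to the disk. The inequality is strict for Kodaira fibrations. Both results come from an integral formula in which $e^2$ measures how far a foliated harmonic measure is from being pluriharmonic. We apply them to families of surface group actions, to the signature of surface bundles and to curves on algebraic surfaces.
\end{abstract}

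\section{Introduction}

An action of a surface group on the circle has one characteristic number, the Euler number. Milnor and Wood \cite{Milnor,Wood} bounded it, Matsumoto \cite{Matsumoto} determined the actions attaining the bound, and Burger--Iozzi--Wienhard \cite{BIW} extended both results to punctured surfaces. Adachi--Matsuda--Nozawa \cite{AMN}, carrying out ideas of Frankel \cite{Frankel} and Thurston \cite{Thurston}, deduced all of this from the curvature of a connection built from a harmonic measure.

Surface groups are the fundamental groups of complex curves, and one may ask what happens for K\"ahler manifolds of higher dimension. For linear representations the answer rests on the theorem of Siu and Sampson \cite{Siu,Sampson} that harmonic maps to symmetric spaces of noncompact type are pluriharmonic. It leads to the factorization theorems of Carlson--Toledo \cite{CT}, Corlette--Simpson \cite{CS} and Delzant--Py \cite{DP}, which say that representations in small groups come from curves or from a short list of rigid sources. For circle actions, there is a classification for lattices of higher rank \cite{Ghys99,BM,DH}, which uses the ambient Lie group. Sufficiently smooth actions give rise to isometric actions on a Hilbert space \cite{Navas}. The group $\Homeo$, however, has no symmetric space, since all its isometric actions have bounded orbits \cite{CF}. Moreover, a new kind of example appears: the fundamental group of a Kodaira fibration \cite{Kodaira} acts on the boundary circle of the fiber group, and this action is not projective and does not come from a curve.

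In this article, we show that harmonic measures can take the place of harmonic maps, and that the square of the Euler class is the only obstruction to the factorization theorem. No regularity of the action is assumed.

Let us describe the setting. Let $\hX$ be a compact connected K\"ahler manifold of dimension $n\geq2$ and $D\subset\hX$ a simple normal crossing divisor, possibly empty. Put $X=\hX\setminus D$ and $\G=\pi_1(X)$, and let $\tX$ be the universal cover. The groups $\G$ include all K\"ahler groups, pure braid groups, torsion-free lattices of $\operatorname{PU}(n,1)$ and torsion-free subgroups of finite index in mapping class groups. The real Euler class of a homomorphism $\rho:\G\to\Homeo$ has a canonical extension
\[
e(\rho)\in H^2(\hX;\R)
\]
(see Section \ref{subs:euler}). For a punctured curve, the same construction gives the Euler number of \cite{BIW}.

We call $\rho$ \emph{elementary} if it preserves a probability measure; then $e(\rho)=0$. We call $\rho$ \emph{reduced} if it is non-elementary and minimal, and its centralizer in $\Homeo$ is trivial. A non-elementary action is semiconjugate to a minimal one, whose centralizer is a finite cyclic group. The action on the quotient of the circle by this group is reduced (see \cite[Section 5]{Ghys01}). We denote it by $\rho_\red$.

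Given a K\"ahler form $\kappa_0$ on $\hX$, we equip $X$ with a complete K\"ahler form $\kappa$ of Poincar\'e type, which equals $\kappa_0$ if $D=\emptyset$. A \emph{harmonic measure} for $\rho$ is an equivariant family $\{\mu_z\}_{z\in\tX}$ of probability measures on $S^1$ that depends harmonically on $z$. One always exists. If $\rho$ is reduced, the measures $\mu_z$ have no atoms, and we put
\[
\varphi_t(z)=\mu_z([0,t]),\qquad
\Omega=d\int_{S^1}d\varphi_t\,\mu_z(dt),\qquad
S_t=\p\bp\varphi_t-\int_{S^1}\p\bp\varphi_s\,\mu_z(ds).
\]
The $2$-form $\Omega$ is the curvature of the averaged connection of \cite{Thurston,AMN}. The forms $S_t$ vanish exactly when $\mu_z$ is pluriharmonic in $z$. Our main result is the following.

\begin{thm}\label{thm:main}
For every homomorphism $\rho:\G\to\Homeo$ and every K\"ahler form $\kappa_0$ on $\hX$, the class $e=e(\rho)$ satisfies
\begin{equation}\label{eq:BG}
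e^2\cdot[\kappa_0]^{n-2}\ \geq\ 6\,e^{2,0}\cdot e^{0,2}\cdot[\kappa_0]^{n-2}\ \geq\ 0 .
\end{equation}
If $\rho$ is reduced, then for every harmonic measure we have
\begin{equation}\label{eq:formula}
e^2\cdot[\kappa_0]^{n-2}=\int_X\Big(12\int_{S^1}S_t\wedge S_t\,\mu_z(dt)+6\,\Omega^{2,0}\wedge\Omega^{0,2}\Big)\wedge\kappa^{n-2},
\end{equation}
and both terms of the integrand are pointwise nonnegative.
\end{thm}

The inequality is analogous to the Bogomolov--Gieseker inequality for stable Higgs bundles \cite{Simpson}. For the action attached to a Kodaira fibration, $e^2$ is three times the signature, which is positive. Reversing the orientation of this $4$-manifold gives $e^2<0$. Hence, unlike the Milnor--Wood inequality, \eqref{eq:BG} is not a topological fact.

As in the case of curves, the extremal case is rigid.

\begin{thm}\label{thm:rigid}
For a reduced action $\rho:\G\to\Homeo$, the following are equivalent.
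\begin{enumerate}
\item[(1)] $e(\rho)^2\cdot[\kappa_0]^{n-2}=0$ for some K\"ahler form $\kappa_0$.
\item[(2)] $e(\rho)^2=0$ in $H^4(\hX;\R)$.
\item[(3)] $\rho$ has a pluriharmonic measure.
\item[(4)] There are a homomorphism $\rho_0:\G\to\PSU$ and a nonconstant $\rho_0$-equivariant holomorphic map $f:\tX\to\D$ such that either
\begin{enumerate}
\item[(a)] $\Lambda=\rho_0(\G)$ is a lattice and $\rho$ factors through $\rho_0:\G\to\Lambda$, or
\item[(b)] $\rho_0(\G)$ is dense and $\rho$ is conjugate to $\rho_0$ by a homeomorphism of $S^1$, which may reverse the orientation.
\end{enumerate}
\end{enumerate}
In this case, every harmonic measure is pulled back from $\D$ by such a map $f$. In case {\rm(b)}, it is given by the Poisson kernel $(1-|f(z)|^2)/|e^{2\pi it}-f(z)|^2$.
\end{thm}

In case (a), the map $f$ descends to a holomorphic map from $X$ to the orbifold curve $\Lambda\backslash\D$, and we say that $\rho$ \emph{comes from a curve}. Case (b) occurs for Hilbert modular varieties, and belongs to the linear theory of \cite{CS}. Thus one intersection number decides whether an arbitrary topological action is of one of these two kinds. We do not classify the actions with $e^2\neq0$.

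We give four applications. The first two concern actions of degree zero.

\begin{cor}\label{cor:degree}
If $e(\rho)\cdot[\kappa_0]^{n-1}=0$ for one K\"ahler form $\kappa_0$, then $e(\rho)=0$, and either $\rho$ is elementary or $\rho_\red$ comes from a curve. In particular, the sign of $e(\rho)\cdot[\kappa_0]^{n-1}$ does not depend on $\kappa_0$.
\end{cor}

\begin{cor}\label{cor:fixed}
Let $X\to B$ be a smooth projective family of curves of genus at least two over a smooth affine curve. Let $\rho$ be a non-elementary action of the fundamental group of a fiber, with Euler number zero, whose semiconjugacy class is fixed by the monodromy. Then there is a holomorphic map from $X$ to a hyperbolic orbifold curve, nonconstant on every fiber, through which $\rho_\red$ factors.
\end{cor}

The next one extends the positivity of the signature of Kodaira fibrations to bundles that carry no complex structure.

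\begin{cor}\label{cor:bundle}
Let $E$ be an oriented surface bundle over a surface, with closed base and fiber of genus at least two. If a compact K\"ahler surface admits a continuous map of positive degree to $E$, then the signature of $E$ is positive or the monodromy is finite.
\end{cor}

The last one combines Theorem \ref{thm:main} with the curvature estimate of \cite{AMN}. It shows that the strict case forces algebraic hyperbolicity, in the sense of Demailly \cite{Demailly}, away from finitely many curves.

\begin{cor}\label{cor:hyp}
Let $\hX$ be a projective surface with an ample divisor $L$. Suppose that $\G$ has a reduced action which does not satisfy condition {\rm(4)} of Theorem \ref{thm:rigid}. Then there is $\varepsilon>0$ such that all but finitely many irreducible curves $C\subset\hX$ satisfy
\[
-\chi(C^\circ)\geq\varepsilon\,L\cdot C,
\]
where $C^\circ$ is the normalization of $C\setminus D$.
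\end{cor}

The proof of \eqref{eq:formula} follows the pattern of the Siu--Sampson formula. There is no invariant metric on the fibers, so integration by parts produces a cubic error term with no sign. The key point is that this term can be computed by a second integration by parts, along the circle. The computation is modeled on the variation of the Monge--Amp\`ere energy, and what is left over is exactly $\Omega\wedge\Omega$. The use of harmonic functions as coordinates for one-dimensional actions goes back to \cite{Frankel,Thurston} and, for random walks, to \cite{DKNP}. For Theorem \ref{thm:rigid}, a further integration by parts shows that a pluriharmonic measure has complex rank one. This is a statement of Castelnuovo--de Franchis type, like those in \cite{NR}. The final alternative between discrete and dense holonomy parallels the one for transversely hyperbolic foliations \cite{Touzet}.

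\paragraph{Convention.}
We identify $S^1$ with $\R/\Z$, and $\D$ denotes the unit disk. Boundedness of forms refers to $\kappa$. We identify $\G$-invariant forms on $\tX$ with forms on $X$. The operators $d,\p,\bp$ act on the variable $z\in\tX$, and a dot denotes the derivative in the circle variable $t$. The letter $C$ in an estimate denotes a constant depending only on $(X,\kappa)$.

\section{Preliminaries}

\subsection{The metric and Harnack's inequality}

Let $s_j$ be sections defining the components of $D$, and fix Hermitian metrics on the corresponding line bundles. For a large constant $A$, the form
\[
\kappa=\kappa_0-\sum_j i\p\bp\log\big(A-\log\|s_j\|^2\big)
\]
is a complete K\"ahler form on $X$ of finite volume. It has bounded geometry in the following sense \cite{Kobayashi,TY}. There are local biholomorphisms from the unit ball to $X$, under which the images of the ball of radius $1/2$ cover $X$, and in which $\kappa$ is uniformly equivalent to the Euclidean metric with uniformly bounded derivatives of each order. Smooth forms on $\hX$ are bounded, and $\kappa-\kappa_0$ is the differential of a bounded form.

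\begin{lem}\label{lem:basic}
\begin{enumerate}
\item If $V$ is a bounded smooth $(2n-1)$-form on $X$ and $dV$ is integrable, then $\int_XdV=0$.
\item Every bounded continuous subharmonic function on $X$ is constant.
\item Every nonnegative harmonic function $v$ on $\tX$ satisfies $|dv|+|\p\bp v|\leq Cv$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is Gaffney's theorem \cite{Gaffney}, because $V$ is integrable. The second holds because a complete manifold of finite volume is parabolic. For the third, lift the charts above to $\tX$ and apply Harnack's inequality and interior elliptic estimates in the unit ball.
\end{proof}

\subsection{Harmonic measures}

\begin{defn}
A \emph{harmonic measure} for $\rho$ is a family $\{\mu_z\}_{z\in\tX}$ of probability measures on $S^1$ such that $\mu_{\gamma z}=\rho(\gamma)_*\mu_z$ for all $\gamma\in\G$, and $z\mapsto\int g\,d\mu_z$ is harmonic for every continuous function $g$. It is \emph{pluriharmonic} if all these functions are pluriharmonic.
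\end{defn}

Integrating $\mu_z$ against the volume of $X$ gives a harmonic measure on the suspension foliation in the sense of Garnett \cite{Garnett}. A pluriharmonic measure is harmonic for every K\"ahler metric.

Elliptic estimates for the functions $\int g\,d\mu_z$ are uniform in $0\leq g\leq1$. Hence $z\mapsto\mu_z$ is smooth for the total variation norm, and $\|d\mu_z\|\leq C$ by Lemma \ref{lem:basic}. In particular, $\mu_z(I)$ is harmonic for every Borel set $I$.

\begin{lem}\label{lem:exist}
Every action has a harmonic measure. If the action is non-elementary, the measures $\mu_z$ have no atoms. If it is minimal, they have full support.
\end{lem}

\begin{proof}
The equivariant measurable families of probability measures, modulo null sets of $\tX$, form a nonempty convex weak-$*$ compact subset of the dual of $L^1(\tX;C(S^1))$. The heat operators of $\tX$ commute with $\G$ and preserve constants, so they act on this set by commuting continuous affine maps. A common fixed point exists by the Markov--Kakutani theorem, and it is represented by a harmonic measure.

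The function $M(z)=\max_t\mu_z(\{t\})$ is bounded, continuous, subharmonic and $\G$-invariant. Hence it is constant. Suppose $M>0$. If $\mu_z(\{t\})=M$ for one $z$, the maximum principle gives the same equality for all $z$. The atoms of mass $M$ therefore form a finite invariant set, and the action is elementary. Finally, the support of $\mu_z$ is independent of $z$ by Harnack's inequality, so it is a closed invariant set.
\end{proof}

The same proof of existence applies to an action of a discrete subgroup of $\PSU$, with $\D$ in place of $\tX$.

\subsection{The Euler class}\label{subs:euler}

Let $\ori:(S^1)^3\to\{0,\pm1\}$ be the orientation cocycle. For finite signed measures, put
\[
o(m_0,m_1,m_2)=\iiint\ori(t_0,t_1,t_2)\,m_0(dt_0)\,m_1(dt_1)\,m_2(dt_2).
\]
If $\xi,\zeta$ have total mass zero, the cocycle identity shows that $\omega(\xi,\zeta):=o(m,\xi,\zeta)$ does not depend on the probability measure $m$. Thus $\omega$ is an alternating bilinear form, invariant under $\Homeo$, and $|\omega(\xi,\zeta)|\leq\|\xi\|\|\zeta\|$. Taking $m=\delta_0$, we obtain
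\begin{equation}\label{eq:omega}
\omega(\xi,\zeta)=2\int_{S^1}\xi([0,t])\,\zeta(dt)\qquad\text{if $\xi$ and $\zeta$ have no atoms.}
\end{equation}

Let $m=\{m_z\}$ be an equivariant family of probability measures, smooth for the total variation norm. It defines a closed $2$-form on $X$,
\[
\Omega(m)=-\tfrac12\,\omega(dm,dm):=-\tfrac12\sum_{a,b}\omega\Big(\frac{\p m}{\p x_a},\frac{\p m}{\p x_b}\Big)\,dx_a\wedge dx_b .
\]
For two such families, bilinearity gives
\begin{equation}\label{eq:trans}
\Omega(m')-\Omega(m)=-\tfrac12\,d\,\omega\big(m'-m,\ d(m'+m)\big).
\end{equation}

Each point of $\hX$ has a neighborhood $U$ such that $\pi_1(U\setminus D)$ is abelian, and an abelian group preserves a probability measure on $S^1$. So we can choose a finite open cover $\{U_i\}$ of $\hX$, together with locally constant equivariant families $\nu_i$ of probability measures over the sets $U_i\setminus D$. Let $\{\lambda_i\}$ be a smooth partition of unity on $\hX$ subordinate to the cover, and put $m^0=\sum_i\lambda_i\nu_i$. Then
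\[
\Omega(m^0)=-\tfrac12\sum_{i,j,k}o(\nu_i,\nu_j,\nu_k)\,\lambda_i\,d\lambda_j\wedge d\lambda_k .
\]
The coefficient $o(\nu_i,\nu_j,\nu_k)$ is locally constant on $(U_i\cap U_j\cap U_k)\setminus D$. Since $D$ does not locally disconnect $\hX$, it extends across $D$. Hence $\Omega(m^0)$ extends to a smooth closed form on $\hX$. For the same reason, the primitive in \eqref{eq:trans} extends smoothly when both families are of this kind.

\begin{defn}
The \emph{Euler class} $e(\rho)\in H^2(\hX;\R)$ is the class of $\Omega(m^0)$.
\end{defn}

This is an instance of Gromov's use of amenable covers in bounded cohomology \cite{Gromov}. If we use small balls in $X$ and Dirac masses $\nu_i$, the form above is the de Rham form of the \v Cech cocycle $-\frac12\ori(\nu_i,\nu_j,\nu_k)$, which represents the real Euler class (see \cite{Iozzi}). So $e(\rho)$ restricts to the usual class on $X$. If $\rho$ is elementary, we can take all $\nu_i$ equal, and $e(\rho)=0$. The definition makes sense for curves as well, and it commutes with pull back to a curve not contained in $D$.

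\begin{prop}\label{prop:GB}
Let $\mu$ be a harmonic measure for $\rho$. Then $\Omega(\mu)$ is bounded, and for every smooth closed form $\chi$ on $\hX$ of degree $2(n-j-l)$ we have
\[
\int_X\Omega(\mu)^j\wedge\kappa^l\wedge\chi=e(\rho)^j\cdot[\kappa_0]^l\cdot[\chi].
\]
\end{prop}

\begin{proof}
Both $\|d\mu\|$ and $\|dm^0\|$ are bounded. Hence $\Omega(\mu)$ is bounded, and by \eqref{eq:trans} it differs from $\Omega(m^0)$ by the differential of a bounded form. The same holds for $\kappa$ and $\kappa_0$. Now replace one factor at a time, using Lemma \ref{lem:basic}(1).
\end{proof}

\begin{rem}\label{rem:curve}
The proposition also holds for a hyperbolic curve $\Sigma$ of finite type with its hyperbolic metric. In that case $2\pi\Omega(\mu)$ is, up to the sign convention, the curvature form $K\operatorname{vol}$ of \cite{AMN}. For an action without finite orbit, \cite[Theorem 1.1]{AMN} states that $|K|\leq1$ and that $\frac1{2\pi}\int_\Sigma K\operatorname{vol}$ is the Euler number of \cite{BIW}. In particular, $|e(\rho)|\leq-\chi(\Sigma)$ for every action.
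\end{rem}

\section{The integral formula for the square of the Euler class}\label{sec:formula}

We prove Theorem \ref{thm:main} in four steps.

\subsection{Step 1: Passing to the reduced action}

The inequality \eqref{eq:BG} is trivial for elementary actions. For the others, the next claim allows us to assume that $\rho$ is reduced.

\begin{claim}\label{claim:red}
If $\rho$ is non-elementary, then $e(\rho_\red)=k\,e(\rho)$, where $k$ is the order of the centralizer of the minimal action semiconjugate to $\rho$.
\end{claim}

\begin{proof}
Let $\mu$ be a harmonic measure for $\rho_\red$. Lift it to the $k$-fold cover of the circle, invariantly under the deck group. Since it has no atoms, it lifts further through the semiconjugacy, which has only countably many nontrivial fibers. We obtain a harmonic measure $\mu'$ for $\rho$, and \eqref{eq:omega} gives $\Omega(\mu)=k\,\Omega(\mu')$. The claim follows from Proposition \ref{prop:GB} and Poincar\'e duality.
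\end{proof}

From now on, $\rho$ is reduced and $\mu$ is a harmonic measure for it.

\subsection{Step 2: The averaged connection and its structure equations}\label{subs:structure}

Fix $z_0\in\tX$. By Lemma \ref{lem:exist}, we may choose the coordinate on $S^1$ so that $\mu_{z_0}=dt$. Extend $\varphi_t(z)=\mu_z([0,t])$ to $t\in\R$ by $\varphi_{t+1}=\varphi_t+1$.

For $s<t$, the function $(\varphi_t-\varphi_s)/(t-s)$ is positive and harmonic, and equals $1$ at $z_0$. By Harnack's inequality and elliptic estimates, it is bounded with all its derivatives on each compact set, uniformly in $s$ and $t$. Thus $t\mapsto\varphi_t$ is Lipschitz with values in every local Sobolev space. It is therefore differentiable almost everywhere, and
\[
\varphi_t=\int_0^th_s\,ds,\qquad\mu_z=h_t(z)\,dt .
\]
Here $h_t$ is a positive harmonic function for almost every $t$, and each of its derivatives in $z$ is locally bounded uniformly in $t$. This justifies all the differentiations under the integral sign, and all the integrations by parts in $t$, that follow. We never differentiate $h_t$ in $t$.

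For a form $\beta=\beta_t$ depending periodically on $t$, write $\langle\beta\rangle=\int_0^1\beta_t\,h_t\,dt$. Define
\[
\alpha=\p\varphi-\langle\p\varphi\rangle,\qquad S=\p\bp\varphi-\langle\p\bp\varphi\rangle .
\]
These forms are periodic and Lipschitz in $t$, and they satisfy
\begin{equation}\label{eq:dots}
\langle\alpha\rangle=0,\quad\langle S\rangle=0,\quad\bar S=-S,\quad\dot\alpha=\p h,\quad\dot S=\p\bp h .
\end{equation}
They are averages over $s$ of derivatives of $\varphi_t-\varphi_s$. For $s,t\in[0,1]$, this harmonic function has constant sign and modulus at most $1$. Hence Lemma \ref{lem:basic}(3) yields
\begin{equation}\label{eq:bounds}
|\alpha|+|S|\leq C,\qquad|\dot\alpha|+|\dot S|\leq Ch .
\end{equation}

Let $\gamma\in\G$, and let $\tilde\gamma$ be a lift of $\rho(\gamma)$ to $\R$. It is bi-Lipschitz, because $\rho(\gamma)_*dt=\mu_{\gamma z_0}$. By the equivariance of $\mu$,
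\begin{equation}\label{eq:equiv}
\varphi_{\tilde\gamma t}(\gamma z)-\varphi_t(z)\quad\text{does not depend on $t$.}
\end{equation}
It follows that $\alpha$ and $S$, as well as the densities $h\,dt$, $\dot\alpha\,dt$ and $\dot S\,dt$, are invariant under the diagonal action of $\G$. Consequently, the integrals over $t\in[0,1]$ in the rest of this section are smooth forms on $X$, and they are bounded by \eqref{eq:bounds}.

Put
\[
G=\int_0^1\dot\alpha\wedge\alpha\,dt,\qquad
H=\int_0^1\dot\alpha\wedge\bar\alpha\,dt=\int_0^1\dot{\bar\alpha}\wedge\alpha\,dt .
\]
The two expressions for $H$ agree by an integration by parts, so $H$ is real. Since $\int_0^1dh\,dt=0$, formula \eqref{eq:omega} gives
\begin{equation}\label{eq:Omega}
\Omega(\mu)=\int_0^1dh\wedge d\varphi\,dt=d\langle d\varphi\rangle=G+2H+\bar G .
\end{equation}
Thus $\Omega(\mu)$ is the form $\Omega$ of the introduction, and $G=\Omega^{2,0}$.

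\begin{claim}\label{claim:structure}
We have $\p\alpha=-G$ and $\p\bar\alpha=S-H$. The form $\p S$ does not depend on $t$.
\end{claim}

\begin{proof}
Differentiating under the integral sign, we find
\begin{align*}
\p\langle\p\varphi\rangle&=\int_0^1\p h\wedge\p\varphi\,dt=G,\\
\p\langle\bp\varphi\rangle&=\int_0^1\p h\wedge\bp\varphi\,dt+\langle\p\bp\varphi\rangle=H+\langle\p\bp\varphi\rangle .
\end{align*}
This proves the two equations. Applying $\p$ to the second gives $\p S=\p H$.
\end{proof}

\subsection{Step 3: Two exact forms}

Consider the bounded $(1,2)$-forms
\[
V_1=\int_0^1h\,\bar\alpha\wedge S\,dt,\qquad V_2=\int_0^1\dot{\bar\alpha}\wedge\alpha\wedge\bar\alpha\,dt .
\]
The first is the form used in the Siu--Sampson argument. Its differential contains the cubic error term
\[
Z=\int_0^1\dot\alpha\wedge\bar\alpha\wedge S\,dt,
\]
and the second form computes this term.

\begin{lem}\label{lem:exact}
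We have
\begin{align}
\p V_1&=\langle S\wedge S\rangle+Z,\label{eq:V1}\\
\p V_2&=-Z-2\bar Z+G\wedge\bar G-H\wedge H.\label{eq:V2}
\end{align}
\end{lem}

\begin{proof}
By \eqref{eq:dots} and Claim \ref{claim:structure},
\[
\p V_1=Z+\big\langle(S-H)\wedge S\big\rangle-\langle\bar\alpha\wedge\p S\rangle .
\]
The forms $H$ and $\p S$ do not depend on $t$, and $\langle S\rangle=\langle\bar\alpha\rangle=0$. This proves \eqref{eq:V1}.

Since $\p\dot{\bar\alpha}=\p\bp h=\dot S$, Claim \ref{claim:structure} also gives
\[
\p V_2=\int_0^1\dot S\wedge\alpha\wedge\bar\alpha\,dt
+\int_0^1\dot{\bar\alpha}\wedge G\wedge\bar\alpha\,dt
+\int_0^1\dot{\bar\alpha}\wedge\alpha\wedge(S-H)\,dt .
\]
The second integral is $G\wedge\bar G$. Because $\bar S=-S$, we have
\[
\int_0^1\dot{\bar\alpha}\wedge\alpha\wedge S\,dt=-\bar Z,
\]
so the third integral is $-\bar Z-H\wedge H$. In the first, we integrate by parts along the circle:
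\[
\int_0^1\dot S\wedge\alpha\wedge\bar\alpha\,dt
=-\int_0^1S\wedge\big(\dot\alpha\wedge\bar\alpha-\dot{\bar\alpha}\wedge\alpha\big)\,dt=-Z-\bar Z .
\]
The sum of the three is \eqref{eq:V2}.
\end{proof}

\subsection{Step 4: Integration over $X$}

For a bounded $4$-form $\beta$, write $J(\beta)=\int_X\beta\wedge\kappa^{n-2}$. Only the $(2,2)$-part of $\beta$ contributes. Hence $d(V_j\wedge\kappa^{n-2})=\p V_j\wedge\kappa^{n-2}$. This form is bounded by Lemma \ref{lem:exact}, so $J(\p V_j)=0$ by Lemma \ref{lem:basic}(1).

The form $\langle S\wedge S\rangle$ is real. Thus \eqref{eq:V1} gives $J(Z)=J(\bar Z)=-J(\langle S\wedge S\rangle)$, and then \eqref{eq:V2} gives
\[
J(H\wedge H)=3J(\langle S\wedge S\rangle)+J(G\wedge\bar G).
\]
By \eqref{eq:Omega}, the $(2,2)$-part of $\Omega\wedge\Omega$ is $4H\wedge H+2G\wedge\bar G$. With Proposition \ref{prop:GB}, we conclude that
\[
e^2\cdot[\kappa_0]^{n-2}=J(\Omega\wedge\Omega)=12J(\langle S\wedge S\rangle)+6J(G\wedge\bar G),
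\]
which is \eqref{eq:formula}.

It remains to examine the signs. Each $\varphi_t$ is harmonic, so $iS_t$ is a real primitive $(1,1)$-form. By the pointwise Hodge--Riemann relations,
\[
S_t\wedge S_t\wedge\kappa^{n-2}=-(iS_t)^2\wedge\kappa^{n-2}\geq0,
\]
with equality only where $S_t=0$. The same relations give $\beta\wedge\bar\beta\wedge\kappa^{n-2}\geq0$ for every $(2,0)$-form $\beta$.

Finally, let $\sigma$ be the holomorphic $2$-form on $\hX$ representing $e^{2,0}$. By Proposition \ref{prop:GB},
\[
J(G\wedge\bar\sigma)=J(\Omega\wedge\bar\sigma)=e^{2,0}\cdot e^{0,2}\cdot[\kappa_0]^{n-2}=J(\sigma\wedge\bar\sigma).
\]
Expanding $J\big((G-\sigma)\wedge\overline{(G-\sigma)}\big)\geq0$, we obtain
\[
J(G\wedge\bar G)\geq e^{2,0}\cdot e^{0,2}\cdot[\kappa_0]^{n-2}\geq0 .
\]
This proves \eqref{eq:BG} and completes the proof of Theorem \ref{thm:main}.

\section{Applications to rigidity theory}

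We first prove Theorem \ref{thm:rigid}. The implication $(2)\Rightarrow(1)$ is trivial.

Assume (1), and let $\mu$ be a harmonic measure for the metric $\kappa$ attached to $\kappa_0$. By Theorem \ref{thm:main}, we have $S_t=0$ for all $t$. So $\p\bp\varphi_t$ does not depend on $t$, and it vanishes because $\varphi_0=0$. Hence $\mu$ is pluriharmonic, which gives (3).

Assume (4). There is a $\rho_0$-equivariant harmonic family $\{\nu_w\}_{w\in\D}$ of probability measures on $S^1$. In case (a) it is provided by the remark after Lemma \ref{lem:exist}. In case (b) we transport the visual measures by the conjugacy. Then $\mu_z=\nu_{f(z)}$ is a pluriharmonic measure. Since $\Omega(\mu)$ is pulled back from $\D$, its square is zero. Proposition \ref{prop:GB} and Poincar\'e duality give (2).

In Sections \ref{subs:rank}--\ref{subs:disk} we prove $(3)\Rightarrow(4)$. Let $\mu$ be a pluriharmonic measure. We keep the notation of Section \ref{subs:structure}, so that $\varphi_t$ and $h_t$ are now pluriharmonic.

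\subsection{Pluriharmonic measures have rank one}\label{subs:rank}

\begin{lem}\label{lem:rank}
We have $\p\varphi_s\wedge\p\varphi_t=0$ for all $s$ and $t$.
\end{lem}

\begin{proof}
Fix $t$. For $s\in[t,t+1]$, put $u=\varphi_s-\varphi_t$, so that $0\leq u\leq1$ and $\p u/\p s=h_s$. Define
\[
I_t=\int_t^{t+1}h_s\,\p u\wedge\bp u\,ds,\qquad Q_t=\int_t^{t+1}u\,h_s\,\bp u\,ds .
\]
Since $\p\bp u=0$, we have
\[
\p Q_t-\bp\bar Q_t=2I_t+\int_t^{t+1}u\,\big(\p h_s\wedge\bp u+\p u\wedge\bp h_s\big)\,ds .
\]
The function $u$ is constant in $z$ for $s=t$ and for $s=t+1$. Hence the $s$-derivative of $u\,\p u\wedge\bp u$ has integral zero, which means that the last integral equals $-I_t$. Therefore
\begin{equation}\label{eq:IQ}
I_t=\p Q_t-\bp\bar Q_t .
\end{equation}

For almost every $t$, the form
\[
T_t=\frac{\p h_t\wedge\bp h_t}{h_t}=\p\bp(h_t\log h_t)
\]
is closed, and $|T_t|\leq Ch_t$. The forms $Q_t$ and $I_t$ are bounded. They are invariant under the diagonal action of $\G$, and so is the density $T_t\,dt$. Thus
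\[
W=\int_0^1(Q_t-\bar Q_t)\wedge T_t\,dt
\]
is a bounded $3$-form on $X$. By \eqref{eq:IQ}, the $(2,2)$-part of $dW$ is $\int_0^1I_t\wedge T_t\,dt$. Lemma \ref{lem:basic}(1) now gives
\[
\int_X\int_0^1\!\int_t^{t+1}\frac{h_s}{h_t}\,(i\p u\wedge\bp u)\wedge(i\p h_t\wedge\bp h_t)\,ds\,dt\wedge\kappa^{n-2}=0 .
\]
The integrand is nonnegative, and it vanishes only where $\p u\wedge\p h_t=0$. So, for almost every $t$, we have $\p(\varphi_s-\varphi_t)\wedge\p h_t=0$ for all $s$. Subtracting the case $s=0$ gives $\p\varphi_s\wedge\p h_t=0$, and we integrate in $t$.
\end{proof}

\subsection{Factorization through a Riemann surface}

Let $\mathcal E=C(S^1,\C)/\C$ be the Banach space of continuous functions modulo constants. The $1$-forms $\p\varphi_t$ are closed and holomorphic. Define a holomorphic map
\[
F:\tX\to\mathcal E,\qquad F(z)(t)=2\int_{z_0}^z\p\varphi_t .
\]
Its real part is $\varphi_t(z)-t$, so $F(z)$ determines $\mu_z$. Since $\rho$ is non-elementary, $F$ is not constant. By Lemma \ref{lem:rank}, it has rank at most one.

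By \eqref{eq:equiv}, the real part of $F(\gamma z)-F(z)\circ\rho(\gamma)^{-1}\in\mathcal E$ does not depend on $z$. This map is holomorphic, so it is constant. Hence each $\gamma\in\G$ determines an affine automorphism $A_\gamma$ of $\mathcal E$ with $F\circ\gamma=A_\gamma\circ F$.

\begin{lem}\label{lem:factor}
There are a connected Riemann surface $R$ with a holomorphic action of $\G$, a surjective equivariant holomorphic map $g:\tX\to R$, and a holomorphic map $c:R\to\mathcal E$, such that $F=c\circ g$.
\end{lem}

\begin{proof}
We use the classical construction of a Riemann surface from germs. A \emph{branch} is a germ of an injective holomorphic map $(\C,0)\to\mathcal E$, up to reparametrization. It is determined by the germ of its image. The set $\mathcal R$ of all branches has holomorphic charts: an injective holomorphic map $c$ on a disk gives the chart sending $\tau$ to the germ of $c$ at $\tau$. Evaluation at the center is a holomorphic map $\mathcal R\to\mathcal E$.

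Let us check that $\mathcal R$ is Hausdorff. Suppose that two distinct branches $c_1,c_2$ have no disjoint neighborhoods. Then $c_1(\tau_k)=c_2(\tau_k')$ for sequences of nonzero numbers tending to $0$, and we may assume $c_1(0)=c_2(0)=0$. Choose a functional $\ell$ that is nonconstant on both branches, and parameters such that $\ell c_1(\tau)=\tau^{m}$ and $\ell c_2(\tau)=\tau^{m'}$. Write $\tau_k=w_k^{m'}$. Along a subsequence, $\tau_k'=\zeta w_k^m$ for a fixed root of unity $\zeta$. By the identity theorem, $c_1(w^{m'})=c_2(\zeta w^m)$ for all small $w$. The two branches then have the same image, a contradiction.

Next we show that $F$ factors through a branch near each point $z$. We use the factorization theorem of Mattei--Moussu \cite{MM}: if a nonconstant holomorphic germ $q$ with $q(z)=0$ is not a proper power, then every holomorphic germ $v$ with $dq\wedge dv=0$ is a holomorphic function of $q$.

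Choose a functional $\ell$ such that $\ell F$ is nonconstant, and write $\ell(F-F(z))=q^m$, where $q$ is not a proper power. Since $F$ has rank at most one, the germ of $\ell'F$ is a function of $q$ for every functional $\ell'$. Take a holomorphic disk $j$ through $z$ with $q\circ j(\tau)=\tau^r$. Testing against functionals, we see that $F\circ j(\tau)=c(\tau^r)$ for a holomorphic germ $c$. Then $\ell'F=\ell'c\circ q$ as germs for every $\ell'$, and so $F=c\circ q$ on any connected neighborhood of $z$ where both sides are defined.

Replacing $q$ by a power, we may assume that the positive exponents in the Taylor series of $c$ have greatest common divisor one. Then $c$ is injective near $0$. Indeed, $\ell(c-c(0))$ is a power of the parameter, so a failure of injectivity would give $c(\zeta\tau)\equiv c(\tau)$ for a root of unity $\zeta\neq1$.

The branch $c$ is determined by the germ of $F$ at $z$, because $q$ is open. Call it $g(z)$. In the chart given by $c$, the map $g$ equals $q$, so $g:\tX\to\mathcal R$ is holomorphic and open. Put $R=g(\tX)$. The maps $A_\gamma$ act on $\mathcal R$, and $g\circ\gamma=A_\gamma\circ g$. This defines the action of $\G$ on $R$.
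\end{proof}

\subsection{The holonomy of the map to the disk}\label{subs:disk}

By Lemma \ref{lem:factor}, the family $\mu_z$ descends to an equivariant harmonic family on $R$. It is nonconstant, so $R$ carries a nonconstant bounded harmonic function and is covered by $\D$. Lift $g$ to a holomorphic map $f:\tX\to\D$. Each $\gamma\in\G$ has a unique lift $\rho_0(\gamma)\in\PSU$ with $f\circ\gamma=\rho_0(\gamma)\circ f$, and $\rho_0$ is a homomorphism.

Pulling the family back from $R$ to $\D$, we obtain a nonconstant harmonic family $\{\nu_w\}_{w\in\D}$ of probability measures, without atoms and with full support, such that
\[
\mu_z=\nu_{f(z)},\qquad\nu_{\rho_0(\gamma)w}=\rho(\gamma)_*\nu_w .
\]

\begin{claim}\label{claim:extend}
There are a closed subgroup $P\subset\PSU$ containing $\rho_0(\G)$ and a continuous homomorphism $\pi:P\to\Homeo$ such that $\rho=\pi\circ\rho_0$ and $\pi(a)_*\nu_w=\nu_{aw}$ for all $a\in P$ and $w\in\D$.
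\end{claim}

\begin{proof}
Consider the closed subgroup
\[
\mathcal P=\{(a,k)\in\PSU\times\Homeo\mid k_*\nu_w=\nu_{aw}\text{ for all }w\in\D\}.
\]
It contains $(\rho_0(\gamma),\rho(\gamma))$ for every $\gamma\in\G$. The distribution functions of the measures $\nu_w$ are homeomorphisms that depend continuously on $w$. The equation $k_*\nu_0=\nu_{a0}$ determines $k$ up to an element of the circle group preserving $\nu_0$. Hence the projection $\mathcal P\to\PSU$ is proper, and its kernel $K$ is a closed subgroup of this circle group.

If $K$ were the whole circle group, all $\nu_w$ would equal $\nu_0$. So $K$ is finite. It is normalized by $\rho(\G)$, and its elements are distinguished by their rotation numbers. Thus $K$ centralizes $\rho(\G)$, and it is trivial because $\rho$ is reduced. The projection is therefore an isomorphism onto a closed subgroup $P$, and $\mathcal P$ is the graph of $\pi$.
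\end{proof}

Suppose that $\Lambda=\rho_0(\G)$ is discrete. If its limit set were not all of $\p\D$, the visual measure of the $\Lambda$-orbit of a small interval outside the limit set would be a nonconstant bounded $\Lambda$-invariant harmonic function on $\D$. Its pull back by $f$ would contradict Lemma \ref{lem:basic}(2). So $\Lambda$ is a finitely generated Fuchsian group of the first kind, that is, a lattice. By Claim \ref{claim:extend}, we are in case (a).

Suppose that $\rho_0(\G)$ is not discrete. The Lie algebra of its closure is nonzero and is normalized by $\rho_0(\G)$. If it were a proper subalgebra, then $\rho_0(\G)$, and hence $\rho(\G)$, would be solvable, and $\rho$ would be elementary. Thus $\rho_0(\G)$ is dense and $P=\PSU$.

This connected group acts on $S^1$ through $\pi$ without a global fixed point. Every orbit is then open, so the action is transitive. The stabilizer of a point is a closed subgroup of codimension one, hence the stabilizer of a point of $\p\D$. It follows that $\pi$ is topologically conjugate to the action on $\p\D$, and we are in case (b). After this conjugation, $\nu_0$ is invariant under rotations, so $\nu_w$ is the visual measure at $w$.

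This proves $(3)\Rightarrow(4)$. Under condition (2), every harmonic measure is pluriharmonic, and the argument applies to it. This gives the last assertion of Theorem \ref{thm:rigid} and completes its proof.

\subsection{Proofs of the corollaries}

Since $e^2\cdot[\kappa_0]^{n-2}=\big((e^{1,1})^2+2e^{2,0}\cdot e^{0,2}\big)\cdot[\kappa_0]^{n-2}$, the inequality \eqref{eq:BG} can be written as
\begin{equation}\label{eq:BG2}
(e^{1,1})^2\cdot[\kappa_0]^{n-2}\geq4\,e^{2,0}\cdot e^{0,2}\cdot[\kappa_0]^{n-2}\geq0 .
\end{equation}
We also note that in case (b) of Theorem \ref{thm:rigid}, the form $\Omega(\nu)$ on $\D$ is invariant under $\PSU$. It is nonzero, because it computes the Euler number of a cocompact Fuchsian group. Thus, in case (b),
\begin{equation}\label{eq:area}
\Omega(\mu)\text{ is a nonzero multiple of the pull back by $f$ of the area form.}
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:degree}]
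The hypothesis says that $e^{1,1}$ is primitive. By the Hodge--Riemann relations, $(e^{1,1})^2\cdot[\kappa_0]^{n-2}\leq0$, with equality only if $e^{1,1}=0$. Now \eqref{eq:BG2} gives $e^{1,1}=0$ and $e^{2,0}=0$.

If $\rho$ is non-elementary, Theorem \ref{thm:rigid} applies to $\rho_\red$ by Claim \ref{claim:red}. In case (b), the degree would be nonzero by \eqref{eq:area} and Proposition \ref{prop:GB}. So we are in case (a). The last assertion follows because the K\"ahler cone is connected.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fixed}]
Let $\Sigma$ be the fiber. Since $B$ is aspherical, $\pi_1(\Sigma)$ is a normal subgroup of $\G=\pi_1(X)$. For $\gamma\in\G$, the action $\delta\mapsto\rho_\red(\gamma\delta\gamma^{-1})$ is semiconjugate to $\rho_\red$. Both are minimal, so they are conjugate by an element of $\Homeo$. This element is unique because the centralizer is trivial. These elements extend $\rho_\red$ to a reduced action of $\G$.

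Choose a compactification $\hX$ on which the map to $B$ extends. The Euler class $e$ of the extended action satisfies $e^{1,1}\cdot\Sigma=0$. Since $\Sigma^2=0$ and $[\Sigma]\neq0$, the Hodge index theorem gives $(e^{1,1})^2\leq0$. Hence $e^2=0$ by \eqref{eq:BG2}, and Theorem \ref{thm:rigid} applies.

If $f$ were constant on a lift of some fiber, then the group of that fiber would preserve a measure $\mu_z$. So $f$ is nonconstant on the lift of every fiber. In case (b), \eqref{eq:area} would give $e\cdot\Sigma\neq0$. Thus we are in case (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundle}]
Let $\Sigma$ be the fiber and $B$ the base. The group $\pi_1(E)$ acts by conjugation on the boundary circle of $\pi_1(\Sigma)$. The Euler class of this action is that of the vertical tangent bundle \cite{Morita}, and its square is $3\sign(E)$ by the signature theorem.

Let $X\to E$ be a map of degree $d>0$ from a compact K\"ahler surface. The image $\G'$ of $\G=\pi_1(X)$ has finite index in $\pi_1(E)$. The subgroup $\G'\cap\pi_1(\Sigma)$ acts as a cocompact Fuchsian group, so the induced action $\rho$ of $\G$ is reduced. Theorem \ref{thm:main} gives $3d\sign(E)=e(\rho)^2\geq0$.

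Suppose $\sign(E)=0$, and apply Theorem \ref{thm:rigid}. In case (b), the dense subgroup $\rho_0(\G)$ would have a nontrivial discrete normal subgroup, which is impossible because $\PSU$ is simple. So we are in case (a).

Consider the Stein factorization of $X\to\Lambda\backslash\D$, and let $N\subset\G$ be the image of the fundamental group of a general fiber. It is a finitely generated normal subgroup contained in $\ker\rho$, and $\G/N$ is the fundamental group of a $2$-orbifold. The image $N'$ of $N$ in $\pi_1(E)$ acts trivially on the circle. Hence $N'$ centralizes $\pi_1(\Sigma)$, and it injects into the kernel of the monodromy in $\pi_1(B)$.

There, $N'$ is a finitely generated normal subgroup of a subgroup of finite index. So it is trivial or has finite index. If it were trivial, then $\G\to\pi_1(E)$ would factor through $\G/N$, whose rational homology vanishes in degree four. As $E$ is aspherical, this would give $d=0$. Thus $N'$ has finite index, and the monodromy is finite.
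\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
By Theorems \ref{thm:main} and \ref{thm:rigid}, the Euler class satisfies $e^2>0$. Then $(e^{1,1})^2>0$ by \eqref{eq:BG2}. Let $\eta$ be the orthogonal projection of $e^{1,1}$ to the real N\'eron--Severi space. The orthogonal complement of this space in $H^{1,1}(\hX;\R)$ is negative definite, so $\eta^2>0$.

Hence one of $\pm\eta$ is big, and it can be written as $\varepsilon L+N$, where $\varepsilon>0$ and $N$ is an effective $\R$-divisor. Let $C$ be an irreducible curve that is not a component of $N$ or of $D$. Then
\[
|e\cdot C|=|\eta\cdot C|\geq\varepsilon\,L\cdot C>0 .
\]
The number $e\cdot C$ is the Euler number of the induced action of $\pi_1(C^\circ)$. It is nonzero, so this group is not abelian and $C^\circ$ is hyperbolic. By Remark \ref{rem:curve}, we have $|e\cdot C|\leq-\chi(C^\circ)$.
\end{proof}

\end{document}
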